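\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\caX}{\mathcal{X}}
\newcommand{\GS}{h_{\mathrm{GS}}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
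\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{df}[prop]{Definition}
\newtheorem{ex}[prop]{Example}

\begin{document}

\title{Irrationality of heights of cycles and of higher cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heights of framed mixed Hodge structures give a global pairing between
higher Chow groups of a variety over a number field. It is defined modulo
the rational span of Borel's regulator, so its non-vanishing is an
irrationality problem. We prove that in every degree $n\ge1$ the pairing is
non-zero and its values span a space of infinite dimension. By the same
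method, the Beilinson--Bloch height of the Gross--Schoen cycle is irrational
for almost all integral members of a one-parameter family of curves over
$\Q$, provided that its geometric height is not zero. Both results come from
a Diophantine theorem on the heights of the fibres of a variation of mixed
Hodge structures. All the statements are unconditional.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Motivation}
Over a number field, Beilinson's height of two homologically trivial cycles
is a sum of local terms. Hain \cite{Hain} identified the term at an infinite
place with an invariant of a mixed Hodge structure. Burgos Gil, Goswami and
Pearlstein \cite{BGGP1,BGGP2} extended this invariant to framed mixed Hodge
structures and applied it to Bloch's higher cycles. They expect their heights
to be the archimedean part of a global height, whose nature they leave open.

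A global pairing of higher cycles had been built by Burgos Gil and Goswami
\cite{BG} from higher arithmetic Chow groups. Its values lie in a real vector
space modulo the image of a regulator. This changes the most basic question
one can ask. A classical height can be proved to be non-zero by computing a
few digits. With rational coefficients the image of the regulator is dense,
so no such computation shows that a height of higher cycles is non-zero. One
needs a proof of irrationality.

For classical cycles the corresponding question is whether a Beilinson--Bloch
height can be proved to be irrational. The main difficulty is the same in
both cases. A height is made of periods and their complex conjugates, and the
usual theorems on values of $G$-functions say nothing about the
transcendental constants that enter these periods.

\subsection*{Global heights and their values}
Let $F$ be a number field and $\Sigma$ the set of its complex embeddings. For
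$N\ge2$ put
\[
  T_N(F)=\R^{\Sigma}/\rho\bigl(K_{2N-1}(F)_\Q\bigr),
\]
where $\rho$ is the regulator, normalized as in \S\ref{sec:pairing}. Let $X$
be smooth and projective over $F$, of pure dimension $d$. For $n\ge1$ and
$p+q=d+n+1$ we define a bilinear pairing
\begin{equation*}
  \langle\ ,\ \rangle\colon \CH^p(X,n)_\Q\times\CH^q(X,n)_\Q
  \longrightarrow T_{n+1}(F).
\end{equation*}
The component of $\langle Z,W\rangle$ at $\sigma$ is the height, in the sense
of \cite{BGGP2}, of a mixed Hodge structure with graded pieces $\Q(0)$,
$\rH^{2p-n-1}(X_\sigma,\Q(p))$ and $\Q(n+1)$.

We say that a property holds for \emph{almost all} positive integers if the
exceptions have natural density zero.

\begin{thmA}
Let $F=\Q(\sqrt{-3})$, and let $E_t$ be the universal elliptic curve of level
$3$, with the parameter $t$ chosen as in \S\ref{sec:eis}. Let $n\ge1$. For
almost all positive integers $t$ the pairing
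\[
  \CH^n(E_t^{\,n-1},n)_\Q\times\CH^n(E_t^{\,n-1},n)_\Q\longrightarrow T_{n+1}(F)
\]
is non-zero. As $t$ varies, its values span a $\Q$-vector space of infinite
dimension.
\end{thmA}

Theorem A is a special case of Theorem \ref{thm:linked}. That theorem treats
any two families of higher cycles whose product vanishes on the base and
whose monodromy satisfies a simple condition.

For a curve $C$ over a global field, let $\GS(C)$ be the Beilinson--Bloch
height of the canonical Gross--Schoen cycle on $C^3$, normalized so that it
is unchanged by field extensions.

\begin{thmB}
Let $U\subset\P^1_\Q$ be an open subset containing $\infty$. Let $C\to U$ be
a smooth projective family of geometrically connected curves of genus
$g\ge3$. Assume that the generic fibre has non-zero Gross--Schoen height over
$\Q(t)$. Then $\GS(C_t)$ is irrational for almost all positive integers $t$.

More precisely, for each $D\ge1$ and almost all $t$, the number $\GS(C_t)$ is
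not algebraic of degree at most $D$. These numbers span a $\Q$-vector space
of infinite dimension.
\end{thmB}

The hypothesis holds for every Lefschetz pencil of plane curves of degree at
least $4$ whose member at $\infty$ is smooth (Example \ref{ex:plane}).

Both theorems rest on the following statement. The word \emph{geometric} is
defined in \S\ref{sec:var}. It is a condition on the graded pieces only.

\begin{thmC}
Let $\caV$ be a framed geometric variation of mixed Hodge structures on an
open subset of $\P^1$ containing $\infty$. Let $h(t)$ be either of the two
heights of the fibre $\caV_t$. Assume that the restriction of $h$ to large
real $t$ is not an algebraic function. Then there are integers $\kappa$ and
$m\ge1$ such that, for every $M$ and every sufficiently large integer $t$,
\[
  \dim_\Q\ \sum_{j=1}^{M}\Q\,h(t+jm)\ \ge\ M-\kappa .
\]
\end{thmC}

These results fall short of what is expected. One would like the pairing to
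be non-degenerate on each variety, and each non-zero height to be
transcendental. We prove neither, and the method does not decide any
prescribed fibre. We also do not compare our mixed Hodge structure with the
structure $H_{Z,W}$ of \cite{BGGP2}, nor our pairing with that of \cite{BG}.

\subsection*{Main ingredients of the proof}
\subsubsection*{Blended extensions}
Two higher cycles define two composable extensions of motives. Their product
lies in $K_{2n}(F)_\Q=0$, so they can be assembled into one object. This
object is unique up to $K_{2n+1}(F)_\Q$. The construction is Grothendieck's
\emph{extension panach\'ee}. Its use for classical heights is found in
Scholl \cite{Scholl}.

\subsubsection*{Elimination of the constants}
Near a smooth fibre, the height is a rational function of finitely many
$G$-functions and finitely many complex constants. The \emph{same} constants
occur at $t+m,\dots,t+Mm$, while the translated $G$-functions are
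algebraically independent because their singularities are disjoint. If too
many of the $M$ heights satisfied relations over $\Q$, the constants could be
eliminated. What remains would contradict the theorem of Galochkin, Bombieri
and Chudnovsky \cite{Gal,Bom,Chu}.

The use of $G$-functions to study periods in families is due to Bombieri and
Andr\'e. So is the idea of combining several relations in order to remove a
transcendental constant \cite[Ch.~IX, X]{An}. The recent paper of Baldi,
Binyamini and Urbanik \cite{BBU} also studies Grothendieck's period
conjecture along families. For $n=1$, Theorem A concerns values of the
Bloch--Wigner function, and is close to the classical results on
dilogarithms near $0$ \cite{Nik}. We know of no earlier non-vanishing result
for $n\ge2$, and of no Gross--Schoen height that was known to be irrational.

\subsection*{Layout}
\S\ref{sec:prel} collects the results that we quote. The Diophantine argument
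is in \S\ref{sec:dioph}. In \S\ref{sec:height} we apply it to variations of
mixed Hodge structures, prove Theorem C, and give a monodromy criterion for
its hypothesis. The global pairing is constructed in \S\ref{sec:main}, where
Theorem A is proved. Theorem B is proved in \S\ref{sec:GS}.

\section{Preliminaries}\label{sec:prel}

\subsection{Framed mixed Hodge structures}\label{sec:framed}
We follow \cite[\S2]{BGGP2}. Let $H$ be a rational mixed Hodge structure. Its
Deligne bigrading is $H_\C=\bigoplus I^{p,q}(F,\overline F)$, where, for two
decreasing filtrations $F$ and $F'$,
\begin{equation}\label{eq:I}
  I^{p,q}(F,F')=F^p\cap W_{p+q}\cap
  \Bigl(F'^{\,q}\cap W_{p+q}+\sum_{j\ge1}F'^{\,q-j}\cap W_{p+q-j-1}\Bigr).
\end{equation}
Let $\Pi_k$ be the projector onto $\bigoplus_{p+q=k}I^{p,q}$. The Deligne
splitting $\delta$ is the nilpotent operator with
\begin{equation}\label{eq:delta}
  e^{-2i\delta}=\sum_k\overline{\Pi_k}\,\Pi_k .
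\end{equation}
Indeed, both sides induce the identity on $\Gr^W$ and carry the grading
$(\Pi_k)$ to its conjugate, and these properties determine an operator.

Fix $N\ge1$. A \emph{framing} of $H$ is a pair of morphisms
$\Q(0)\to\Gr^W_0H$ and $\Gr^W_{-2N}H\to\Q(N)$. The Betti generators lift
uniquely to elements $e\in I^{0,0}_H$ and $e^\vee\in I^{N,N}_{H^\vee}$. The
two heights are
\[
  \Ht_1(H)=\im\langle e^\vee,\overline e\rangle,\qquad
  \Ht_2(H)=\langle e^\vee,\delta e\rangle .
\]
They are additive in each half of the framing and on direct sums. They are
unchanged by morphisms that respect the framings. If $H$ has at most three
weights, then $\delta^3=0$ and $\Ht_1=-2\Ht_2$. We abbreviate $\Ht=\Ht_1$.

\begin{lem}\label{lem:baer}
Let $E$ be a mixed Hodge structure with weights $>-2N$, together with a
morphism $\Q(0)\to\Gr^W_0E$. Then $\Ht\colon\Ext^1(E,\Q(N))\to\R$ is additive.
\end{lem}
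\begin{proof}
Let $H,H'$ be two extensions. Frame $H\oplus H'$ and $H\times_EH'$ by the
diagonal in weight $0$ and by the sum in weight $-2N$. Then $H\times_EH'$ has
framed morphisms to $H\oplus H'$ and to the Baer sum.
\end{proof}

\subsection{Motives and their Hodge realization}\label{sec:motives}
Let $S$ be smooth over a number field $F$. Let $\DM(S)$ be the category of
constructible motives with rational coefficients \cite{CD}. For
$\pi\colon\caX\to S$ smooth and projective,
\[
  \Hom_{\DM(S)}(\Q,\pi_*\Q(p)[a])=\rH^a_{\mathcal M}(\caX,\Q(p))
  =\CH^p(\caX,2p-a)_\Q .
\]
For each $\sigma\in\Sigma$ there is a realization functor from $\DM(S)$ to
the derived category of mixed Hodge modules on $S_\sigma$. It commutes with
the six operations \cite{Tub}. All the objects used below have lisse
cohomology sheaves. These sheaves are therefore admissible variations of
mixed Hodge structures \cite{Saito}, and their formation commutes with
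passage to a fibre.

We use Borel's theorem \cite{Borel} in the following form. For $N\ge2$,
\begin{equation}\label{eq:borel}
  \rH^2_{\mathcal M}(F,\Q(N))=0,\qquad
  \dim\rH^1_{\mathcal M}(F,\Q(N))=\dim K_{2N-1}(F)_\Q<\infty .
\end{equation}
The last dimension is $1$ if $F$ is imaginary quadratic.

\subsection{$G$-functions}\label{sec:G}
A $G$-function is a series $\sum a_kz^k\in\Qb[[z]]$ that satisfies a linear
differential equation over $\Qb(z)$ and has the following growth property.
The conjugates of $a_k$, and the common denominator of $a_0,\dots,a_k$, are
bounded by $C^{k+1}$ for some $C$. The following facts are in
\cite[Ch.~I, IV--VI]{An}.

\begin{enumerate}[label=(G\arabic*)]
\item $G$-functions form a $\Qb$-algebra, which contains the elements of
$\Qb(z)$ regular at $0$. It is stable under $d/dz$, under $\int_0^z$, under
Galois conjugation of the coefficients, and under $z\mapsto z/(1+az)$ for
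$a\in\Qb$. Each $G$-function is a $\Qb$-linear combination of $G$-functions
with rational coefficients.
\item The minimal differential equation of a $G$-function has only regular
singularities on $\P^1$.
\item Consider a smooth projective family over a neighbourhood of $z=0$ in
$\P^1_{\Qb}$. In a $\Qb$-rational frame, the fundamental matrix of the
Gauss--Manin connection that equals the identity at $0$ has $G$-functions as
entries.
\end{enumerate}

\begin{thm}[{Galochkin, Bombieri, Chudnovsky \cite{Gal,Bom,Chu}; see
\cite[Ch.~VI, VII]{An}}]\label{thm:GBC}
Let $f_1,\dots,f_r\in\Q[[z]]$ be $G$-functions, linearly independent over
$\Q(z)$, whose $\Q(z)$-span is stable under $d/dz$. Then
$f_1(1/t),\dots,f_r(1/t)$ are linearly independent over $\Q$ for all
sufficiently large integers $t$.
\end{thm}

\begin{cor}\label{cor:GBC}
Let $f_1,\dots,f_r\in\Q[[z]]$ be $G$-functions, algebraically independent
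over $\Q(z)$, and let $e\ge1$. For all sufficiently large integers $t$, no
non-zero polynomial over $\Q$ of degree at most $e$ vanishes at
$(f_1(1/t),\dots,f_r(1/t))$.
\end{cor}
\begin{proof}
The monomials of degree at most $e$ in the $f_i$ are linearly independent
over $\Q(z)$. Together with their derivatives they span a finite-dimensional
space stable under $d/dz$. Complete them to a basis using some of these
derivatives, and apply Theorem \ref{thm:GBC}.
\end{proof}

From now on $z=1/t$. We write $\caG$ for the $\C$-span of the $G$-functions
in $z$. It is a ring of holomorphic germs at $t=\infty$. It is stable under
$f\mapsto f^*$, where $f^*(t)=\overline{f(\overline t)}$.

\subsection{Differential Galois groups}
The Galois group of a system over $\C(t)$ with regular singularities is the
Zariski closure of its monodromy group. Its dimension is the transcendence
degree of the Picard--Vessiot field \cite[Ch.~1, 5]{vdPS}.

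\begin{lem}\label{lem:disjoint}
Consider finitely many systems over $\C(t)$ with regular singularities.
Assume that their sets $S_j\subset\C$ of finite singular points are pairwise
disjoint. Then the Galois group of their direct sum is the product of their
Galois groups. In particular, their Picard--Vessiot fields are algebraically
independent over $\C(t)$.
\end{lem}
\begin{proof}
Loops around the points of $S_j$ generate $\pi_1(\C\setminus S_j)$, and they
are trivial in $\pi_1(\C\setminus S_k)$ for $k\ne j$. Hence
$\pi_1(\C\setminus\bigcup S_j)\to\prod_j\pi_1(\C\setminus S_j)$ is
surjective. So the monodromy group of the sum is the product of the monodromy
groups, and the same holds for the Zariski closures.
\end{proof}

\section{Values along an arithmetic progression}\label{sec:dioph}

\begin{df}
An analytic function $h\colon(R,\infty)\to\C$ is of \emph{type $G$} if it is
algebraic over the field generated by $t$, $\log t$ and $\caG$.
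\end{df}

\begin{thm}\label{thm:dioph}
Let $h$ be of type $G$ and not algebraic over $\C(t)$. There are integers
$\kappa,m\ge1$ with the following property.

Let $M,D\ge1$ and $s\ge0$, and let $t$ be an integer that is sufficiently
large in terms of $h,M,D,s$. Let $V\subset\A^M\times\A^s$ be a closed subset
defined by polynomials over $\Q$ of degree at most $D$. If
\[
  \bigl(h(t+m),\dots,h(t+Mm),\theta\bigr)\in V(\C)
\]
for some $\theta\in\C^s$, then $\dim V\ge M-\kappa$.
\end{thm}

\begin{proof}
\emph{Step 1: the constants.}
By (G1), $h$ is algebraic over a field $\C(t,\log t,g_1,\dots,g_r)$, where
the $g_i$ are $G$-functions with rational coefficients. Choose a
transcendence basis $x=(x_1,\dots,x_\tau)$ of this field over $\C(t)$, with
$x_1=\log t$ and with $x_2,\dots,x_\tau$ among the $g_i$. There is an
irreducible polynomial $P\in\C[T,X_1,\dots,X_\tau,Y]$ such that
\[
  P(t,x(t),h(t))=0 .
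\]
Since $h$ is not algebraic over $\C(t)$, the polynomial $P$ involves some
$X_i$. Write $P=\sum_\alpha P_\alpha(T,Y)X^\alpha$. By irreducibility the
$P_\alpha$ have no common factor, so they have finitely many common zeros in
$\C^2$. Therefore
\begin{equation}\label{eq:nonzero}
  P(t,X,y)\ne0\ \text{ in }\C[X]\qquad
  \text{for all large $t$ and all $y\in\C$.}
\end{equation}
Let $\mathcal P$ be the affine space, defined over $\Q$, of all polynomials
whose monomials are among those of $P$. Put $\kappa=\dim\mathcal P+1$.

\emph{Step 2: the translates.}
By (G2), the $x_i$ lie in the Picard--Vessiot field of a system with regular
singularities. Let $S\subset\C$ be its set of finite singular points, and let
$m$ be an integer larger than the diameter of $S$. The sets $S-jm$ are
pairwise disjoint. By Lemma \ref{lem:disjoint}, the functions $x_i(t+jm)$,
for $1\le i\le\tau$ and $0\le j\le M$, are algebraically independent over
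$\C(t)$. For $1\le j\le M$ put
\[
  \xi_{j,1}(t)=x_1(t+jm)-x_1(t)=\log(1+jm/t),\qquad
  \xi_{j,i}(t)=x_i(t+jm)\quad(i\ge2).
\]
These $M\tau$ functions are algebraically independent over $\C(t)$. By (G1)
they are $G$-functions in $1/t$ with rational coefficients.

\emph{Step 3: elimination.}
Suppose that $t$ and $V$ are as in the statement and that $\dim V<M-\kappa$.
Let $\mathcal W$ be the constructible set of all points
\[
  \bigl(P',\ell,(y,\theta'),(X_{j,i})\bigr)\in
  \mathcal P\times\A^1\times V\times\A^{M\tau}
\]
such that, for each $j=1,\dots,M$, the polynomial $P'(t+jm,X,y_j)$ in $X$ is
not zero and
\[
  P'\bigl(t+jm,\;X_{j,1}+\ell,\;X_{j,2},\dots,X_{j,\tau},\;y_j\bigr)=0 .
\]
The set $\mathcal W$ is defined over $\Q$. Each fibre of
$\mathcal W\to\mathcal P\times\A^1\times V$ is contained in a product of $M$
hypersurfaces of $\A^\tau$. Hence
\[
  \dim\mathcal W\le\kappa+\dim V+M(\tau-1)<M\tau .
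\]
The image of $\mathcal W$ in $\A^{M\tau}$ is therefore not dense.

As $t$ and the equations of $V$ vary, these images are fibres of a single
constructible set. Their Zariski closures thus have degree bounded in terms
of $h,M,D,s$. The closure in question is defined over $\Q$. So it lies in the
zero set of a non-zero polynomial over $\Q$ of degree at most $e$, where $e$
depends only on $h,M,D,s$.

Now take $P'=P$, $\ell=\log t$, $y_j=h(t+jm)$, $\theta'=\theta$ and
$X_{j,i}=\xi_{j,i}(t)$. By \eqref{eq:nonzero} this is a point of $\mathcal W$
when $t$ is large. The numbers $\xi_{j,i}(t)$ then satisfy a non-trivial
relation over $\Q$ of degree at most $e$. For large $t$ this contradicts
Corollary \ref{cor:GBC}.
\end{proof}

No bound on the heights of the equations of $V$ is needed. This is essential,
because we have no control on the denominators of a hypothetical rational
value of $h$.

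\begin{cor}\label{cor:density}
Let $h$, $\kappa$, $m$ be as in Theorem \ref{thm:dioph}.
\begin{enumerate}
\item For every $M$ and all large integers $t$, the numbers $h(t+jm)$,
$1\le j\le M$, span a $\Q$-vector space of dimension at least $M-\kappa$.
\item Let $\Theta\subset\C$ be a finite-dimensional $\Q$-vector space and let
$D\ge1$. For almost all positive integers $t$, the set $h(t)+\Theta$ contains
no algebraic number of degree at most $D$.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), take $s=0$ and let $V$ be the smallest rational linear subspace
containing the point.

For (ii), let $\theta_1,\dots,\theta_s$ be a basis of $\Theta$. Fix $M$ and a
large $t$. Let $J$ be the set of $j\in\{1,\dots,M\}$ such that $t+jm$ is an
exception. For $j\in J$ there are rational numbers $r_{jk}$ and a non-zero
polynomial $Q_j\in\Q[Y]$ of degree at most $D$ with
\[
  Q_j\Bigl(h(t+jm)+\sum_kr_{jk}\theta_k\Bigr)=0 .
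\]
The corresponding equations define a subset of $\A^M\times\A^s$ of dimension
at most $M+s-|J|$. By the theorem, $|J|\le\kappa+s$. Applying this to
consecutive blocks in each residue class modulo $m$, we see that the
exceptions have upper density at most $(\kappa+s)/M$. Finally, $M$ is
arbitrary.
\end{proof}

\section{Height of a variation of mixed Hodge structures}\label{sec:height}

\subsection{Geometric variations}\label{sec:var}
Let $U\subsetneq\P^1_{\Qb}$ be an open subset containing $\infty$, where
$\Qb\subset\C$. An admissible variation of mixed Hodge structures $\caV$ on
$U(\C)$ is \emph{geometric} if each graded piece is a direct summand of a
variation $R^i\pi_*\Q(j)$, with $\pi$ a smooth projective morphism to $U$
defined over $\Qb$. Nothing is assumed about the field of definition of the
extensions between the graded pieces. A framing of $\caV$ is given by
morphisms of variations.

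By admissibility, $\caV$ has an underlying algebraic vector bundle. Its
connection has regular singularities, and $F$ and $W$ are filtrations by
algebraic subbundles. Fix a rational flat basis on a disc around $\infty$,
and let $V$ be its span. Choose an algebraic frame on $U$ adapted to $F$. Let
$\Phi(t)$ be the matrix whose columns express this frame in the flat basis.
Put
\[
  \caF=\C(t)(\Phi,\Phi^*),
\]
a field of meromorphic germs at $\infty$. The columns of $\Phi$ and of
$\Phi^*$ define two filtrations $F$ and $F^*$ on $V\otimes\caF$. At a large
real $t$ they specialize to $F_t$ and $\overline{F_t}$.

\begin{prop}\label{prop:typeG}
Let $\caV$ be framed and geometric. For large real $t$, the functions
$\Ht_1(\caV_t)$ and $\Ht_2(\caV_t)$ are given by elements of $\caF$. They are
of type $G$.
\end{prop}
\begin{proof}
Sums and intersections of subspaces of $V\otimes\caF$ commute with
specialization at all large $t$. Indeed, only finitely many non-zero minors
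are involved, and a non-zero germ has no zero or pole for large $t$. So
\eqref{eq:I} defines bigradings $I^{p,q}(F,F^*)$ and $I^{p,q}(F^*,F)$ of
$V\otimes\caF$. They specialize to the Deligne bigrading and to its
conjugate. It follows that $e$, $e^\vee$ and their conjugates have
coordinates in $\caF$. By \eqref{eq:delta}, so does $\delta$. This proves the
first assertion.

It remains to show that $\Phi$ has entries in $\caG$. Remove the point $t=0$
from $U$, so that $z$ is a coordinate on $U$. By (G1), the ring
$\caO(U_\C)=\caO(U)\otimes_{\Qb}\C$ is contained in $\caG$.

Choose an algebraic frame adapted to $W$. In it $\nabla=d+A\,dz$, where $A$
is block triangular with entries in $\caO(U_\C)$. Each graded piece is a
summand of a Gauss--Manin connection, and the projector is algebraic because
the singularities are regular. The dual of a graded piece is of the same
kind. By (G3), each diagonal block of $A$ therefore has a fundamental matrix
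$\Psi_{ii}$ such that $\Psi_{ii}$ and $\Psi_{ii}^{-1}$ have entries in
$\caG$. The other blocks of a fundamental matrix $\Psi$ are obtained
recursively from
\[
  \Psi_{ij}=-\Psi_{ii}\int_0^z\Psi_{ii}^{-1}\sum_{k\ne i}A_{ik}\Psi_{kj}\,dz .
\]
Hence $\Psi$ and $\Psi^{-1}$ have entries in $\caG$. The matrix $\Phi$ is
obtained from $\Psi^{-1}$ by multiplying by a constant matrix and by a matrix
over $\caO(U_\C)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Combine Proposition \ref{prop:typeG} and Corollary \ref{cor:density}(i).
\end{proof}

\subsection{A monodromy criterion}
Assume now that the weights of $\caV$ lie in $[-2N,0]$. Assume also that the
framing consists of isomorphisms $\Gr^W_0\cong\Q(0)$ and
$W_{-2N}\cong\Q(N)$. Let $u\in V$ be the Betti generator of $W_{-2N}$, and
let $\varepsilon\colon V\to\Gr^W_0=\Q$ be the projection. For $c\in\C$ define
the \emph{transvection}
\[
  g_c(v)=v+c\,\varepsilon(v)\,u .
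\]
Let $S\subset\C$ be the complement of $U(\C)$. Let $G\subset\GL(V_\C)$ be the
Zariski closure of the monodromy group.

\begin{prop}\label{prop:criterion}
Assume that $S\cap\overline S=\emptyset$ and that $g_c\in G$ for some
$c\ne0$. Then $\Ht(\caV_t)$, for large real $t$, is not an algebraic
function.
\end{prop}
\begin{proof}
Let $e(F,F^*)$ be the element of $I^{0,0}(F,F^*)$ on which $\varepsilon$
takes the value $1$. Let $e^\vee(F,F^*)$ be the functional that is $1$ on $u$
and vanishes on $I^{p,q}(F,F^*)$ for $(p,q)\ne(-N,-N)$. The height is given
by the element
\[
  h(F,F^*)=\frac1{2i}\Bigl(\langle e^\vee(F,F^*),e(F^*,F)\rangle
  -\langle e^\vee(F^*,F),e(F,F^*)\rangle\Bigr)\in\caF .
\]
Put $g=g_c$. We claim that
\begin{equation}\label{eq:shift}
  I^{p,q}(gF,F^*)=g\,I^{p,q}(F,F^*),\qquad I^{p,q}(F^*,gF)=I^{p,q}(F^*,F).
\end{equation}
For $p+q<0$ this is clear, because $g$ is the identity on $W_{-1}$. The only
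other non-zero piece is
\[
  I^{0,0}(F,F')=F^0\cap T(F'),\qquad
  T(F')=F'^{\,0}+\sum_{j\ge1}F'^{\,-j}\cap W_{-j-1}.
\]
The term $j=N$ of the sum contains $u$. Hence $T(gF')=gT(F')=T(F')$ for
$F'=F$ and for $F'=F^*$. This gives \eqref{eq:shift}.

When $F$ is replaced by $gF$, the element $e(F,F^*)$ therefore increases by
$cu$, and $e^\vee(F,F^*)$ decreases by $c\varepsilon$. The other two elements
do not change. Thus
\[
  h(gF,F^*)=h(F,F^*)+ic .
\]

The matrices $\Phi$ and $\Phi^*$ solve systems with regular singularities,
located in $S$ and in $\overline S$ respectively. The Galois group of the
first system is $G$, acting on $\Phi$ by left multiplication. By Lemma
\ref{lem:disjoint} there is an automorphism $\alpha$ of $\caF$ over $\C(t)$
with $\alpha\Phi=g\Phi$ and $\alpha\Phi^*=\Phi^*$. It fixes $W$, $u$ and
$\varepsilon$, so $\alpha h=h+ic$. The orbit of $h$ under $\alpha$ is
infinite, and $h$ is not algebraic over $\C(t)$.
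\end{proof}

\section{Main construction}\label{sec:main}

\subsection{The mixed Hodge structure of a pair of higher cycles}
\label{sec:blend}
Let $S$ be either $\Spec F$ or an open subset of $\P^1_F$. Let
$\pi\colon\caX\to S$ be smooth and projective, of pure relative dimension
$d$. Take
\[
  Z\in\CH^p(\caX,n)_\Q,\qquad W\in\CH^q(\caX,n)_\Q,\qquad
  n\ge1,\quad p+q=d+n+1 .
\]
Put $N=n+1$ and $A=\pi_*\Q(p)[2p-n-1]$. The class $Z$ is a morphism
$\Q[-1]\to A$. Multiplication by $W$, followed by the trace, is a morphism
$A\to\Q(N)[1]$, which we also denote by $W$. Up to sign, their composite is
\[
  \pi_*(Z\cdot W)\in\rH^2_{\mathcal M}(S,\Q(N)).
\]
Assume that this class is zero. By \eqref{eq:borel} this is automatic when
$S=\Spec F$.

Choose a distinguished triangle
\[
  \Q[-1]\xrightarrow{\,Z\,}A\longrightarrow E\longrightarrow\Q .
\]
By our assumption, $W$ extends to a morphism $w\colon E\to\Q(N)[1]$. Two
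extensions differ by the composite of $E\to\Q$ with an element of
$\rH^1_{\mathcal M}(S,\Q(N))$. Complete $w$ to a triangle
\[
  \Q(N)\longrightarrow B\longrightarrow E\xrightarrow{\,w\,}\Q(N)[1].
\]
For $\sigma\in\Sigma$, let $H_\sigma(w)$ be the cohomology sheaf in degree
$0$ of the realization of $B$.

\begin{lem}\label{lem:graded}
The graded pieces of $H_\sigma(w)$ are
\[
  \Q(0),\qquad \mathcal M=R^{2p-n-1}\pi_*\Q(p),\qquad \Q(N),
\]
in weights $0$, $-N$ and $-2N$. The class of $H_\sigma(w)$ in
$\Ext^1(\mathcal H^0E,\Q(N))$ is an additive function of $w$.
\end{lem}
\begin{proof}
The realization of $A$ has cohomology $\mathcal H^iA$ pure of weight $i-N$,
and $N\ge2$. The map $\Q\to\mathcal H^1A$ is zero because $1-N\ne0$. So
$\mathcal H^0E$ is an extension of $\Q$ by $\mathcal H^0A=\mathcal M$, and
$\mathcal H^{-1}E=\mathcal H^{-1}A$. There is no non-zero map
$\mathcal H^{-1}E\to\Q(N)$ because $-1-N\ne-2N$. Hence $\mathcal H^0B$ is an
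extension of $\mathcal H^0E$ by $\Q(N)$. Its class is the image of $w$ under
\[
  \Hom(E,\Q(N)[1])\longrightarrow\Hom(\tau_{\le0}E,\Q(N)[1])
  =\Ext^1(\mathcal H^0E,\Q(N)). \qedhere
\]
\end{proof}

In particular $H_\sigma(w)$ is framed. It has three weights, so its two
heights carry the same information.

\subsection{The global height pairing}\label{sec:pairing}
Let $S=\Spec F$ and write $X$ for $\caX$. An element $\gamma$ of
$\rH^1_{\mathcal M}(F,\Q(N))=K_{2N-1}(F)_\Q$ realizes to extensions
$\gamma_\sigma$ of $\Q(0)$ by $\Q(N)$. Put
$\rho(\gamma)=(\Ht(\gamma_\sigma))_\sigma$. Up to a non-zero real factor this
is Beilinson's regulator, and hence Borel's. We only use that its image has
finite dimension over $\Q$.

\begin{df}
The \emph{global height} of $Z$ and $W$ is the class
\[
  \langle Z,W\rangle=\bigl(\Ht(H_\sigma(w))\bigr)_{\sigma\in\Sigma}\in T_N(F).
\]
\end{df}

\begin{prop}\label{prop:pairing}
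The global height does not depend on the choices. It is bilinear in $Z$ and
$W$, and additive over the connected components of $X$.
\end{prop}
\begin{proof}
Two triangles built on $Z$ are isomorphic by a map that is the identity on
$A$ and on $\Q$. So only the choice of $w$ matters. By Lemmas \ref{lem:baer}
and \ref{lem:graded}, the vector of heights is additive in $w$. If $w$ is the
composite of $E\to\Q$ with $\gamma$, then $H_\sigma(w)$ has a framed morphism
to $\gamma_\sigma$, and the vector of heights is $\rho(\gamma)$. This proves
the independence, and also the additivity in $W$.

For the additivity in $Z$, carry out the construction with
$(Z,Z')\colon\Q^2[-1]\to A$ in place of $Z$. It gives mixed Hodge structures
$\widetilde H_\sigma$ with $\Gr^W_0=\Q^2$. Pull back along the three maps
$\Q\to\Q^2$ given by $(1,0)$, $(0,1)$ and $(1,1)$. We obtain structures
attached to $Z$, $Z'$ and $Z+Z'$, with framed morphisms to
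$\widetilde H_\sigma$. The height is additive in the framing, which gives the
claim.

Finally, suppose that $Z$ is supported on a component $X_1$. Then
$A=A_1\oplus A_2$, and we may take $E=E_1\oplus A_2$. The inclusion of $E_1$
induces a framed morphism, so
$\langle Z,W\rangle=\langle Z|_{X_1},W|_{X_1}\rangle$. The general case
follows from the additivity in $Z$.
\end{proof}

\subsection{Linked families}
Let now $S=U\subsetneq\P^1_F$ contain $\infty$, and fix $\sigma\in\Sigma$.
Let $\Gamma$ be the fundamental group of $U_\sigma(\C)$, and let $M$ be the
complexified fibre of $\mathcal M$ at $\infty$.

By the Leray spectral sequence and Poincar\'e duality, the Betti classes of
$Z$ and $W$ have components in $\rH^1(\Gamma,M)$ and $\rH^1(\Gamma,M^\vee)$.
Up to sign, these are the classes of the two extensions of local systems that
make up $H_\sigma(w)$. Choosing cocycles, we get a homomorphism
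\[
  \Gamma\longrightarrow(M\oplus M^\vee)\rtimes\GL(M).
\]
Let $G_1$ be the Zariski closure of its image, and put
$K=G_1\cap(M\oplus M^\vee)$. This vector space does not depend on the
cocycles.

\begin{df}
The classes $Z$ and $W$ are \emph{linked} at $\sigma$ if $K$ is not isotropic
for the form $\omega\bigl((x,y),(x',y')\bigr)=y(x')-y'(x)$.
\end{df}

\begin{thm}\label{thm:linked}
Assume that
\begin{enumerate}
\item $\pi_*(Z\cdot W)=0$ in $\rH^2_{\mathcal M}(U,\Q(n+1))$;
\item $Z$ and $W$ are linked at $\sigma$;
\item the complement of $U_\sigma(\C)$ is disjoint from its complex
conjugate.
\end{enumerate}
Let $T\subset T_{n+1}(F)$ be any finite-dimensional $\Q$-vector space. Then
$\langle Z_t,W_t\rangle\notin T$ for almost all positive integers $t$.
\end{thm}
\begin{proof}
By (i) the construction of \S\ref{sec:blend} can be made over $U$. It gives a
framed geometric variation $\caV=H_\sigma(w)$. The construction commutes with
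restriction to a point $t\in U(F)$. Hence $\langle Z_t,W_t\rangle$ has a
representative in $\R^\Sigma$ whose component at $\sigma$ is
$h(t)=\Ht(\caV_t)$.

The algebraic monodromy group $G$ of $\caV$ maps onto $G_1$. Lift two
elements $k,k'\in K$ to $G$. The lifts act trivially on the three graded
pieces. Their commutator is then the transvection $g_c$ with
$c=\pm\omega(k,k')$. By (ii) we can arrange that $c\ne0$. By (iii) and
Propositions \ref{prop:typeG} and \ref{prop:criterion}, the function $h$ is
of type $G$ and is not algebraic.

By \eqref{eq:borel}, the inverse image of $T$ in $\R^\Sigma$ has finite
dimension over $\Q$. Let $\Theta\subset\R$ be its projection to the component
$\sigma$. If $\langle Z_t,W_t\rangle\in T$, then $h(t)\in\Theta$. By
Corollary \ref{cor:density}(ii), such $t$ have density zero.
\end{proof}

The coordinate on $\P^1_F$ is at our disposal. If $\sigma$ is not real, we
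can always move a point of $U(F)$ to $\infty$, and then translate so that all
the punctures lie in the upper half-plane. Condition (iii) then holds.

\subsection{Eisenstein classes}\label{sec:eis}
Let $F=\Q(\sqrt{-3})$ and fix $\sigma$. Let $Y$ be the modular curve of full
level $3$, viewed as a curve over $F$. It is the complement of four rational
points in $\P^1_F$, and the fundamental group of $Y_\sigma(\C)$ is
$\Gamma(3)$. Choose a coordinate $t$ as just explained. Let $\caE\to Y$ be
the universal elliptic curve, with fibres $E_t$.

For $k\ge1$, let $\pi\colon\caE^k\to Y$ be its $k$-th power. Let $L$ be the
representation $\Sym^k$ of $\SL_2$, which occurs once in $R^k\pi_*\C$. We use
Beilinson's Eisenstein symbols \cite{Bei}; see also \cite[\S4]{DS}. They give
classes in $\CH^{k+1}(\caE^k,k+1)_\Q$ whose Betti realizations lie in
$\rH^1(\Gamma(3),L)$ and have arbitrary rational residues at the cusps. The
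four cusps of $\Gamma(3)$ are regular. So there are four classes
$Z_1,\dots,Z_4$ whose realizations in $\rH^1(\Gamma(3),L)$ are linearly
independent.

\begin{proof}[Proof of Theorem A]
Suppose first that $n\ge2$, and put $k=n-1$. By localization and
\eqref{eq:borel},
\[
  \rH^2_{\mathcal M}(Y,\Q(n+1))\cong\rH^1_{\mathcal M}(F,\Q(n))^{3}
\]
has dimension $3$. The rational $4\times4$ matrices $(a_{ij})$ with
$a_{ji}=(-1)^{k+1}a_{ij}$ form a space of dimension at least $6$. So one of
them is non-zero and satisfies
\[
  \sum_{i,j}a_{ij}\,\pi_*(Z_i\cdot Z_j)=0 .
\]
Let $\caX$ be the disjoint union of four copies of $\caE^k$. On the $i$-th
copy, let $Z$ be $Z_i$ and let $W$ be $\sum_ja_{ij}Z_j$. Here $p=q=n$ and
$d=n-1$. Conditions (i) and (iii) of Theorem \ref{thm:linked} hold, and we
check (ii).

Cocycles for the $Z_i$ define a homomorphism
$\Gamma(3)\to L^4\rtimes\SL_2$. Let $G'$ be the Zariski closure of its image.
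It maps onto $\SL_2$, so $G'\cap L^4$ is a subrepresentation of $L^4$.
Suppose that it is a proper one. Since $L$ is irreducible, it is then killed
by a map $(x_i)\mapsto\sum\lambda_ix_i$ with $\lambda\ne0$. The same linear
combination of the cocycles comes from an algebraic cocycle of $\SL_2$, so it
is a coboundary. This contradicts the independence of the $Z_i$. Hence
$L^4\subset G'$.

The group $G_1$ is the image of $G'$, so $K$ contains the image of $L^4$. Let
$Q$ be the Poincar\'e pairing on $L$. It is non-degenerate and
$(-1)^k$-symmetric. For $x,x'\in L^4$, the value of $\omega$ on their images
is, up to sign,
\[
  \sum_{i,j}a_{ij}\bigl(Q(x'_i,x_j)-Q(x_i,x'_j)\bigr)
  =-2\sum_{i,j}a_{ij}\,Q(x_i,x'_j).
\]
This is not identically zero, so $Z$ and $W$ are linked.

By Proposition \ref{prop:pairing},
$\langle Z_t,W_t\rangle=\sum a_{ij}\langle Z_{i,t},Z_{j,t}\rangle$, where the
pairings on the right are taken on $E_t^{\,k}$. Theorem \ref{thm:linked} with
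$T=0$ gives the first assertion. The case of general $T$ gives the second.

For $n=1$ the variety $E_t^{\,n-1}$ is $\Spec F$. Take
$\caX=U=\Spec F[v,1/v,1/(1-v)]$, with a coordinate $t$ chosen as above, and
put $Z=v$ and $W=1-v$. The group $\rH^2_{\mathcal M}(U,\Q(2))$ injects into
$K_2(F(v))_\Q$, so $Z\cdot W=0$ by the Steinberg relation. The monodromies of
$\log v$ and $\log(1-v)$ are independent, so $K=M\oplus M^\vee$. Theorem
\ref{thm:linked} applies again.
\end{proof}

\section{The height of the Gross--Schoen cycle}\label{sec:GS}

\subsection{Zhang's formula}
Let $C$ be a curve of genus $g\ge2$ with semistable reduction over a number
field, or over a function field in one variable. Zhang
\cite[\S\S1.3, 1.4]{Zhang} attaches to each place $v$ an invariant
$\lambda(C_v)$ and proves
\begin{equation}\label{eq:zhang}
  \frac{g-1}{6(2g+1)}\,\GS(C)=\deg\det\rH^0(\omega)
  -\sum_v\lambda(C_v)\log Nv .
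\end{equation}
Both sides are normalized here by the degree of the ground field. The
determinant has its stable integral structure and its Hodge metric.

At a finite place, $\lambda(C_v)$ depends only on the polarized metrized
reduction graph. It is homogeneous of degree one in the lengths of the edges,
and it is rational when they are rational. At a complex place we need the
following facts, for $g\ge3$.

\begin{enumerate}[label=(H\arabic*)]
\item In a family of curves, let $s$ be a holomorphic frame of the
determinant of the Hodge bundle. Then
$\partial\overline\partial(\log\|s\|+\lambda)$ is a constant multiple of the
curvature of the biextension metric that Hain and Reed \cite{HR} attach to
the Ceresa normal function. This is de Jong's theorem \cite{dJ}.
\item In an algebraic degeneration with local parameter $\zeta$, the function
$\lambda$ is $O(\log|\zeta|^{-1})$ \cite{dJS}. The same bound holds for the
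height of an admissible variation with graded pieces $\Q(0)$, a piece of
weight $-1$, and $\Q(1)$ \cite{Pearl}.
\end{enumerate}

\subsection{Proof of Theorem B}
Shrink $U$, keeping $\infty$, so that it is affine and the determinant of the
Hodge bundle has a frame $s$ defined over $\Q$. Let $f_1,\dots,f_r\in\Z[t]$
be the primitive irreducible polynomials of the closed points outside $U$.
Put $c_g=\frac{g-1}{6(2g+1)}$. For an integer $t\in U(\Q)$, formula
\eqref{eq:zhang} reads
\begin{equation}\label{eq:split}
  c_g\,\GS(C_t)=-\log\|s(t)\|-\lambda(C_t(\C))+\sum_p\mu_p(t)\log p .
\end{equation}
Here $\mu_p(t)\in\Q$ is the order of $s(t)$ with respect to the stable model
at $p$, minus the invariant $\lambda$ of the reduction graph. Both are
computed with $\ord_p(p)=1$. Let $a_j\in\Q$ be the analogous number for the
generic fibre at the place $f_j$ of $\Q(t)$. By \eqref{eq:zhang} over
$\Q(t)$, the hypothesis of the theorem says that
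\begin{equation}\label{eq:geom}
  a=\sum_ja_j\deg f_j\ne0 .
\end{equation}

\begin{lem}\label{lem:finite}
There is a finite set of primes $\mathcal S$ such that
$\mu_p(t)=\sum_ja_j\ord_pf_j(t)$ for all $p\notin\mathcal S$ and all integers
$t\in U(\Q)$.
\end{lem}
\begin{proof}
Choose a finite cover $B\to\P^1$, with $B$ a smooth projective curve, over
which the family has a stable model. Let $\Delta\subset B$ be the reduced
inverse image of the complement of $U$. After inverting a finite set
$\mathcal S$ of primes, these data spread out so that:
\begin{itemize}
\item $B$ is smooth and finite over $\P^1$, and $\Delta$ is finite \'etale
over the base;
\item the model is smooth outside $\Delta$, and its dual graph is constant
along each component of $\Delta$;
\item each node has an \'etale local equation $xy=\varpi^e$, where $\varpi$
is a local equation of $\Delta$ and $e$ is the thickness of the node in
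characteristic zero;
\item the divisors of $s$ and of the $f_j$ have no vertical components.
\end{itemize}
Let $p\notin\mathcal S$, and lift $t$ to a point $b\in B(\overline{\Z}_p)$.
If the reduction of $b$ is not in $\Delta$, both sides of the formula vanish.

Otherwise it lies on exactly one component of $\Delta$, which lies over some
$f_j$. Let $\nu$ be the valuation of $\varpi(b)$. The reduction graph of
$C_t$ is the graph along that component, with all lengths multiplied by
$\nu$. Likewise, the valuations of $s(t)$ and of $f_j(t)$ are $\nu$ times the
orders of $s$ and of $f_j$ along the component. The formula follows from the
homogeneity of $\lambda$.
\end{proof}

For large real $t$ define
\[
  h(t)=-\log\|s(t)\|-\lambda(C_t(\C))+\sum_ja_j\log|f_j(t)| .
\]
By \eqref{eq:split}, Lemma \ref{lem:finite} and the product formula, for all
large integers $t$ we have
\begin{equation}\label{eq:modlogs}
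  c_g\,\GS(C_t)-h(t)\in\sum_{p\in\mathcal S}\Q\log p .
\end{equation}

\begin{lem}\label{lem:GStypeG}
The function $h$ is of type $G$ and is not algebraic.
\end{lem}
\begin{proof}
The Ceresa normal function is an admissible extension of $\Q(0)$ by the
variation $\mathcal M=(\Lambda^3\rH^1/\rH^1)(2)$, which has weight $-1$. The
polarization turns it into an extension of $\mathcal M$ by $\Q(1)$. The
product of these two extensions lies in the group $\Ext^2(\Q,\Q(1))$ of mixed
Hodge modules on $U_\C$. This group is zero, because $\rH^2(U(\C))=0$ and
$\rH^1(U(\C),\Q(1))$ is a sum of copies of $\Q(0)$.

So the two extensions are blended in an admissible variation $\caV$ with
graded pieces $\Q(0)$, $\mathcal M$ and $\Q(1)$. It is geometric, since
$\mathcal M$ is a summand of the cohomology of $C^3$. By \cite{Hain}, the
form $\partial\overline\partial\Ht(\caV_t)$ is a non-zero constant multiple
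of the curvature of the biextension metric. By (H1) there is a real constant
$\beta$ such that
\[
  \log\|s(t)\|+\lambda(C_t(\C))+\beta\Ht(\caV_t)
\]
is harmonic on $U(\C)$. By (H2) and the logarithmic growth of the Hodge
metric, it grows at most logarithmically at the punctures. It is therefore a
constant plus a real linear combination of the functions $\log|t-b|$, where
$b\in\Qb$ runs over the punctures.

For large real $t$,
\[
  \log|t-b|=\log t+\tfrac12\log(1-b/t)+\tfrac12\log(1-\overline b/t),
\]
and the last two terms are $G$-functions. The same formula applies to the
linear factors of the $f_j$. Together with Proposition \ref{prop:typeG}, this
shows that $h$ is of type $G$.

Since $\infty\in U$, we have $h(t)=a\log t+O(1)$ as $t\to+\infty$. By
\eqref{eq:geom}, $a\ne0$. No algebraic function has this growth.
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Corollary \ref{cor:density}(ii) to $h$, with
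$\Theta=\sum_{p\in\mathcal S}\Q\log p$. By \eqref{eq:modlogs}, for almost all
$t$ the number $\GS(C_t)$ is not algebraic of degree at most $D$. The
assertion on the span follows from \eqref{eq:modlogs} and Corollary
\ref{cor:density}(i).
\end{proof}

\begin{ex}\label{ex:plane}
Take a Lefschetz pencil of plane curves of degree $d\ge4$ over $\Q$, smooth
at $\infty$. The Hodge bundle has degree $g=(d-1)(d-2)/2$. There are
$3(d-1)^2$ singular fibres, each irreducible with one node. Each of them has
$\lambda=g/(8g+4)$ \cite[\S4.4]{Zhang}. The right-hand side of
\eqref{eq:zhang} is
\[
  g-\frac{3(d-1)^2g}{8g+4}=\frac{g\,(d-3)^2}{8g+4}>0 .
\]
So almost all integral members of the pencil have an irrational Gross--Schoen
height.
\end{ex}

\end{document}
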